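\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[T1]{fontenc}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Riesz bases after a small correction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $S\subset\R^d$ be a set of finite measure, and suppose that
$L^2(S)$ has no Riesz basis of exponentials, or only badly conditioned
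ones. Can this be repaired by changing $S$ a little? One would like the
quality of the new basis to depend on the size of the change and on
nothing else. One would also like the change to go in one direction:
to discard a small part of $S$, or to add a small part to it. We shall
see that the first wish can always be granted, and that the second, in
general, cannot.

Kozma and Nitzan \cite{KN15} proved that every finite union of
intervals has a Riesz basis of exponentials, with integer frequencies
if the set lies in $[0,1]$. Bases are also known for finite unions of
boxes \cite{KN16}, for bounded sets which multi-tile by a lattice
\cite{GL14,K15}, and for convex polytopes with symmetric faces
\cite{DL22}. In all these results the Riesz bounds depend on the set.
The first set with no Riesz basis was found by Kozma, Nitzan and
Olevskii \cite{KNO23}, and more examples on the line are given by Lee
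\cite{L26}. Recently Wan \cite{W26} and Ortega-Cerd\`a \cite{OC26}
showed that the ball and the triangle have none. Chen and Zheng
\cite{CZ26} extended this to further convex bodies, and also found a
condition on the essential boundary which excludes compact nowhere dense
sets. Each of these theorems concerns the set itself, and leaves open
whether some subset or some slightly larger set has a basis.

Bounds which do not depend on the set are known if one gives up half of
the definition of a basis. Bourgain and Tzafriri \cite{BT87} obtained
them for Riesz sequences. Nitzan, Olevskii and Ulanovskii \cite{NOU16}
obtained them for frames, using the solution of the Kadison--Singer
problem \cite{MSS15}, and Bownik and van Velthoven \cite{BV24} brought
the density of such frames within a factor $1+\eps$ of the critical one.
Our first result gives bounds of this kind for bases.

\begin{theorem}\label{thm:two}
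For every $\eps>0$ there is a constant $K=K(\eps)$ with the following
property. For every $d$ and every measurable $S\subset[0,1]^d$ of
positive measure there are a finite union of boxes $S'\subset[0,1]^d$
and a set $\La\subset\Z^d$ such that
\[
|S\triangle S'|\le\eps|S|
\]
and $\{e^{2\pi i\langle\la,x\rangle}\}_{\la\in\La}$ is a Riesz basis in
$L^2(S')$ with bounds $|S|/K$ and $K|S|$.
\end{theorem}

By truncation and dilation, the same holds for every set of finite
measure in $\R^d$, with real frequencies. The correction both adds and
removes points. The next theorem shows that it must do both, even if we
ask for no control of the bounds and allow the correction to be large.

\begin{theorem}\label{thm:one}
For every $d$ and every $\eps>0$ there is an open set $U\subset\R^d$
with $|U|<\eps$ such that the following holds. Let $S$ be a set of
finite positive measure for which $L^2(S)$ has a Riesz basis of
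exponentials.
\begin{itemize}
\item[i.] If $S$ is bounded, then $|S\cap U|>0$.
\item[ii.] If $\Omega\supset S$ is open and $|\Omega\setminus S|>0$,
then $|(U\cap\Omega)\setminus S|>0$.
\end{itemize}
\end{theorem}

Thus $[0,1]^d\setminus U$ is a compact set of almost full measure,
\emph{no subset of which} has a Riesz basis of exponentials. Taking
$\Omega=\R^d$ we see that \emph{no set of finite measure containing} $U$
has one either. Boundedness is needed in the first part, since the
complement of $U$ contains an unbounded fundamental domain of $\Z^d$.

The second part has no analogue for compact sets. They can be repaired
by addition alone, and at a polynomial cost, provided we may add pieces
which lie far away.

\begin{theorem}\label{thm:compact}
Let $0<\eps<1$. Every compact set $S\subset\R^d$ of positive measure is
contained in a finite union of cubes $S'$, with $|S'|\le(1+\eps)|S|$,
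which has a Riesz basis of exponentials with bounds $c\eps^5|S|$ and
$C|S|$. The constants $c,C>0$ are absolute.
\end{theorem}

Restricting this basis to $S$ gives a frame of nearly critical density
with uniform bounds, as in \cite{BV24}. The new point is that the frame
is the restriction of a basis.

It may seem that Theorem \ref{thm:two} should follow by approximating
$S$ with intervals and applying \cite{KN15}. But the number of
intervals is not under control, and the bounds deteriorate with it.
Instead we scramble $S$ by a random automorphism of a cyclic group.
This makes its points nearly pairwise independent, and after a small
change Avdonin's theorem applies, with the roles of the set and of the
frequencies exchanged. The exchange is a finite version of the duality
of Matei and Meyer \cite{MM10}, which was combined with Avdonin's
theorem in \cite{KL11,GL18} to construct bases for bounded remainder
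sets.

The proof of Theorem \ref{thm:one} starts from the observation, basic
also in \cite{KNO23,W26,OC26}, that a Riesz basis for $S$ is one for all
translates of $S$. The difficulty is that $U$ has to be chosen before
both $S$ and $\La$. (A set which defeats countably many frequency sets
given in advance was constructed by Lee \cite{L21}.) We overcome it with
a pseudorandom set into which the heavy part of any measure can be
translated, without disturbing the light part. Theorem
\ref{thm:compact} comes from completing a frame to a square matrix with
unimodular entries.

We do not characterize the sets which have a Riesz basis, and we do not
find the true growth of $K(\eps)$. The exponent $5$ in Theorem
\ref{thm:compact} is not claimed to be sharp.

\section{Preliminaries}

\subsection{Systems of exponentials}\label{sec:systems}

Write $e(s)=e^{2\pi is}$, $e_\la(x)=e(\langle\la,x\rangle)$ and
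$E(\La)=\{e_\la\}_{\la\in\La}$. The system $E(\La)$ is a \emph{Riesz
basis} in $L^2(S)$, with bounds $A$ and $B$, if it is complete and
\[
A\sum|a_\la|^2\le\int_S\Big|\sum a_\la e_\la\Big|^2\le B\sum|a_\la|^2
\]
for all finite sums. We use the following standard facts, see
\cite{Y01}. Such a basis satisfies
\begin{equation}\label{eq:frame}
A\|f\|^2\le\sum_{\la\in\La}|\langle f,e_\la\rangle|^2\le B\|f\|^2
\qquad\forall f\in L^2(S).
\end{equation}
It has a biorthogonal system $\{g_\la\}$, which is a Riesz basis with
bounds $1/B$ and $1/A$; we extend each $g_\la$ by zero outside $S$. The
system $E(\La)$ is a Riesz basis on every translate of $S$, with the
same bounds. If $D$ is a positive diagonal matrix then $E(D^{-1}\La)$
is a Riesz basis on $DS$, and the bounds are multiplied by $\det D$.

Since $\int_S|e_\la-e_\mu|^2\ge2A$ for $\la\ne\mu$, the set $\La$ is
separated. Consequently the right inequality in \eqref{eq:frame} holds,
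with some constant, on every bounded set.

\subsection{Unions of cubes}

The following reduction to matrices is well known, see e.g.\
\cite{K15}.

\begin{lemma}\label{lem:matrix}
Let $Q\subset\Z^d$ have $n$ points, let $a_1,\dotsc,a_n\in\R^d$, and let
$M=(e(\langle a_i,q\rangle))_{i\le n,\,q\in Q}$. The system
$\{e_{a_i+l}\}_{i\le n,\,l\in\Z^d}$ is a Riesz basis on $Q+[0,1)^d$ with
bounds $A,B>0$ if and only if the squares of the singular values of $M$
lie in $[A,B]$.
\end{lemma}

\begin{proof}
The number $\langle f,e_{a_i+l}\rangle$ is the $l$-th Fourier
coefficient on $[0,1)^d$ of
$\overline{e_{a_i}(x)}\sum_q\overline{M_{iq}}f(x+q)$. Hence, up to
unitary maps, $f\mapsto(\langle f,e_{a_i+l}\rangle)$ is pointwise
multiplication by $\overline M$ on $L^2([0,1)^d;\CC^n)$.
\end{proof}

\subsection{Avdonin's theorem}

We need the theorem of Avdonin \cite{A79} together with the fact that
the bounds depend only on the parameters. Explicit estimates are given
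in \cite{AN25}.

\begin{thm*}[Avdonin]
Let $\eta>0$ and $P\in\N$. Suppose that the real numbers
$\{y_j\}_{j\in\Z}$ satisfy $|y_j-y_k|\ge\eta$ for $j\neq k$,
$|y_j-j|\le P$, and
\[
\Big|\sum_{j=bP}^{(b+1)P-1}(y_j-j)\Big|\le\frac P8\qquad\forall b\in\Z.
\]
Then $E(\{y_j\})$ is a Riesz basis in $L^2[0,1]$, with bounds depending
only on $\eta$ and $P$.
\end{thm*}

\subsection{Conventions}

The letters $c$ and $C$ stand for positive constants whose values may
vary between occurrences. In \S\ref{sec:one} they may depend on the set
and the basis at hand; in \S\ref{sec:compact} they are absolute. Sets
are taken to be Borel, and $B(x,\rho)$ is an open ball. The norm of a
matrix is its operator norm.

\section{The basic lemma}

In this section we prove Theorem \ref{thm:two}. We first show that a
set of points on a circle, which is evenly spread in a rather weak
sense, is close to a set with a well conditioned Vandermonde matrix.

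Fix $0<\eta\le\frac1{10}$ and put $\ell=\lceil\eta^{-2}\rceil$ and
$P=512\ell^2$. Let $n$ be a multiple of $P$, and let $N$ be an integer
with $h=n/N\le1-\eta$. We work in the circle $\R/n\Z$, with the grid
$G=h\Z/n\Z$. The arcs $[b\ell,(b+1)\ell)$ are called \emph{cells} and
the arcs $[bP,(b+1)P)$ \emph{blocks}. A point of a set $X\subset G$ is
\emph{crowded} if another point of $X$ is at distance less than $\eta$
from it. Define
\[
\df(X)=\sum_{\text{cells }I}\big|\#(X\cap I)-\ell\big|
+\#\{\text{crowded points of }X\}.
\]

\begin{lemma}\label{lem:basic}
For every $X\subset G$ there is a set $X'\subset G$ of $n$ points with
\[
\#(X\triangle X')\le2\df(X)+\eta n,
\]
such that the squares of the singular values of
$(e(jx/n))_{0\le j<n,\,x\in X'}$ lie in $[An,Bn]$. Here $A,B>0$ depend
only on $\eta$.
\end{lemma}

\begin{proof}
Suppose that a set has no crowded points, and that some cell contains at
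most $\ell$ of its points. We claim that a grid point of this cell can
be added without creating crowded points. The cell contains more than
$\ell/h-1\ge\ell+1$ grid points. If $h\ge\eta$, any unused one will do.
If $h<\eta$, note that at most $\ell+2$ points of the set are at
distance less than $\eta$ from the cell. Each of them excludes at most
$3\eta/h$ grid points, and $3\eta(\ell+2)/h<\ell/h-1$. This proves the
claim.

Now remove the crowded points of $X$, and then remove or add points
until every cell contains exactly $\ell$ of them. This takes at most
$2\df(X)$ changes and leaves no crowded points. Regard the result as an
$n$-periodic subset of $\R$, and enumerate it in increasing order so
that $y_0$ is its first non-negative point. Then $|y_j-j|\le\ell$. For
a given block let $\Sigma$ be the sum of $y_j-j$ over the $P$ points in
the block, so that $|\Sigma|\le\ell P$.

As long as the block contains $P$ points, $\Sigma$ is the sum of their
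positions minus a fixed number. We reduce $|\Sigma|$ by a sequence of
moves. The $i$-th move involves cells number $i$ and $i+32\ell$ of the
block. It removes a point from one of them and, using the claim, adds a
point to the other. This changes $\Sigma$ by an amount between $P/32$
and $P/8$, with the sign of our choice. So after at most $32\ell$ moves
we have $|\Sigma|\le P/8$. No cell was used twice, so the claim was
applicable each time. Do this in every block of the circle, and call the
result $X'$. The number of additional changes is at most
$64\ell n/P\le\eta n$.

The periodic set $X'+n\Z$ has $P$ points in every block, so its
increasing enumeration satisfies $|y_j-j|\le P$. Thus all the conditions
of Avdonin's theorem hold, and we get a Riesz basis in $L^2[0,1]$ with
bounds $A,B$ depending only on $\eta$. By dilation,
$\bigcup_{x\in X'}(x/n+\Z)$ gives a Riesz basis on $[0,n)$ with bounds
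$An,Bn$. Apply lemma \ref{lem:matrix} with $Q=\{0,\dotsc,n-1\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
We may assume that $\eps<1$. Let $\eta=\eps/20$. If $|S|>1-2\eta$ take
$S'=[0,1]^d$ and $\La=\Z^d$, so assume the opposite.

Let $p_1,\dotsc,p_d$ be distinct primes, all larger than a number $p$
which will be taken large depending on $S$, $d$ and $\eta$. The group
$\Gamma=\prod\Z/p_i\Z$ is cyclic of order $N=\prod p_i$. Let
$q\in\Gamma$ label the box $\prod[q_i/p_i,(q_i+1)/p_i)$, and for
$Q\subset\Gamma$ let $S_Q$ be the union of the corresponding boxes. If
$p$ is large we can choose $Q$ so that $|S\triangle S_Q|\le\eta|S|$ and
$n=\#Q$ is a multiple of $P$. Then $h=n/N=|S_Q|$ satisfies
$|S|/2\le h\le1-\eta$.

Choose $u\in\Gamma$ and a generator $\gamma$ of $\Gamma$ uniformly and
independently, and put
\[
X=\{hm:\ m\in\Z/N\Z,\ u+m\gamma\in Q\}\subset G.
\]
Each grid point belongs to $X$ with probability $h$. If
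$0<|m-m'|<p$ then $(u+m\gamma,u+m'\gamma)$ is uniformly distributed
among the pairs which differ in every coordinate. So, for large $p$,
any two distinct grid points at distance at most $\ell$ both belong to
$X$ with probability at most
\[
h^2\prod_i(1-1/p_i)^{-1}\le h^2(1+1/\ell).
\]
For a cell $I$, the number $\#(X\cap I)$ therefore has mean $\mu$ with
$|\mu-\ell|\le1$, and variance at most $\mu+\mu^2/\ell\le3\ell$. Hence
$\EE|\#(X\cap I)-\ell|\le3\sqrt\ell\le3\eta\ell$. The expected number of
crowded points is at most $N\cdot(2\eta/h)\cdot2h^2=4\eta n$. Thus
$\EE\df(X)\le7\eta n$. Fix $u$ and $\gamma$ with $\df(X)\le7\eta n$.

Take $X'$ from lemma \ref{lem:basic}, and let
$Q'=\{u+m\gamma:hm\in X'\}$ and $S'=S_{Q'}$. Then
\[
|S\triangle S'|\le\eta|S|+15\eta h\le\eps|S|.
\]
Let $\chi$ be the character of $\Gamma$ with $\chi(\gamma)=e(1/N)$.
Since $\chi^j(u+m\gamma)=\chi^j(u)e(jm/N)$, the matrix
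$(\chi^j(q))_{0\le j<n,\,q\in Q'}$ has the same singular values as the
matrix in lemma \ref{lem:basic}. Write
$\chi^j(q)=e(\sum_ib_{j,i}q_i/p_i)$ with $b_j\in\Z^d$. By lemma
\ref{lem:matrix} and a dilation, the set
\[
\La=\bigcup_{j=0}^{n-1}\big(b_j+p_1\Z\times\dotsb\times p_d\Z\big)
\subset\Z^d
\]
gives a Riesz basis in $L^2(S')$ with bounds $Ah$ and $Bh$. As
$|S|/2\le h\le2|S|$, we are done.
\end{proof}

\section{One-sided corrections}\label{sec:one}

\subsection{Auxiliary results}

All we shall need about the set $U$ is contained in the following lemma.

\begin{lemma}\label{lem:U}
For every $n\in\N$ and $\eps>0$ there are an open set $U\subset\R^d$,
$|U|<\eps$, and a number $\rho>0$ with the following property. Let $Y$
be a set disjoint from $U$, let $\nu$ be a finite positive measure on
$[-n,n]^d$, and let $x\in[-n,n]^d$. Then there is $t\in[0,1/n]^d$ such
that $B(x,\rho)+t\subset U$ and
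\[
\nu(Y-t)\le2n^d\int_{[0,1/n]^d}\nu(Y-s)\,ds+\frac3n\,\nu(\R^d).
\]
\end{lemma}

In words, one can move a given point into $U$ and still do almost as
well as a random translation does. The proof is combinatorial and is
given in \S\ref{sec:U}. Apply the lemma for every $n$, with
$2^{-n}\eps$ in place of $\eps$, to get sets $U_n$ and numbers $\rho_n$.
The set of Theorem \ref{thm:one} is $U=\bigcup_nU_n$.

\begin{lemma}\label{lem:escape}
Let $Y$ be disjoint from $U$, and let $X$ be bounded. Let $F_R(x,y)$,
$R\ge1$, be non-negative functions on $X\times\R^d$. Assume that, as
$R\to\infty$,
\begin{itemize}
\item[a.] $\int\big(\int_XF_R(x,y)\,dx-f(y)\big)_+dy\to0$ for some
non-negative $f\in L^1(\R^d)$;
\item[b.] $\int_X\int_{Y\setminus B(x,\rho)}F_R(x,y)\,dy\,dx\to0$ for
every $\rho>0$.
\end{itemize}
Then for every $t_0>0$,
\[
\lim_{R\to\infty}\int_X\Big(\inf_{|t|\le t_0}\int_{Y-t}F_R(x,y)\,dy\Big)dx=0.
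\]
\end{lemma}

\begin{proof}
The inner integral is continuous in $t$, so the infimum is measurable.
Take $n$ so large that $X\subset J=[-n,n]^d$ and $\sqrt d/n\le t_0$.
For $x\in X$ let $\nu_x$ be the measure $F_R(x,y)\,dy$ restricted to
$J\setminus B(x,\rho_n)$. Let $t$ be given by lemma \ref{lem:U} for
$U_n$, $\nu_x$ and $x$. Then $Y-t$ misses $B(x,\rho_n)$, so
\[
\int_{Y-t}F_R(x,y)\,dy\le\int_{\R^d\setminus J}F_R(x,y)\,dy
+2n^d\int_{[0,1/n]^d}\nu_x(Y-s)\,ds+\frac3n\nu_x(\R^d).
\]
Use $\nu_x(Y-s)\le\nu_x(Y)+\nu_x((Y-s)\setminus Y)$, integrate over $x$
and let $R\to\infty$. By our two assumptions, the upper limit of the
quantity in the lemma is at most
\[
\int_{\R^d\setminus J}f+2\sup_{s\in[0,1/n]^d}\int_{(Y-s)\setminus Y}f
+\frac3n\int f.
\]
This tends to zero as $n\to\infty$; for the middle term, use the
continuity of translation in measure on bounded sets.
\end{proof}

From now on $E(\La)$ is a Riesz basis in $L^2(S)$ with bounds $A,B$ and
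biorthogonal system $\{g_\la\}$. Put $W_R=[-R,R]^d$, $V_R=(2R)^d$ and
$\La_R=\La\cap W_R$. By separation, any translate of $W_R$ contains at
most $CV_R$ points of $\La$, for $R\ge1$. Define
\[
T_R(x,y)=\sum_{\la\in\La_R}\overline{g_\la(x)}\,e_\la(y),\qquad
D_R(x,y)=\int_{W_R}e_\xi(y-x)\,d\xi.
\]
Note that $|D_R|^2/V_R$ is the Fej\'er kernel in the variable $y-x$. It
has integral one and concentrates at the origin. The next lemma compares
the two kernels, in the spirit of the proof of Landau's theorem in
\cite{NO12}.

\begin{lemma}\label{lem:kernel}
As $R\to\infty$ we have $\int_S\int_S|T_R-D_R|^2=o(V_R)$. Further, the
functions $\gamma_R=V_R^{-1}\sum_{\la\in\La_R}|g_\la|^2$ satisfy
$\int(\gamma_R-2/A)_+\to0$.
\end{lemma}

\begin{proof}
Let $T$ and $D$ be the operators on $L^2(S)$ with these kernels, $x$
being the variable of integration. Then $Te_\la=e_\la$ for
$\la\in\La_R$, and $Te_\la=0$ for all other $\la\in\La$. The operator
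$D$ restricts the Fourier transform to $W_R$ and then restricts the
function to $S$. Let $w=|\widehat{\one_S}|^2\in L^1(\R^d)$. By
Plancherel's theorem, $\|(T-D)e_\la\|^2$ is at most the integral of
$w(\xi-\la)$ over $\R^d\setminus W_R$ if $\la\in\La_R$, and over $W_R$
otherwise. Since $E(\La)$ is a Riesz basis, the Hilbert--Schmidt norm
satisfies
\[
\|T-D\|_{HS}^2\le\frac1A\sum_{\la\in\La}\|(T-D)e_\la\|^2
\le\frac1A\int w(u)\,\#\big(\La\cap(W_R\triangle(W_R-u))\big)\,du.
\]
The cardinality is at most $CV_R$ for all $u$, and is $O(R^{d-1})$ for
each fixed $u$. The first assertion follows by dominated convergence.
For the second, note that for $x\in S$
\[
A\gamma_R(x)\le\frac1{V_R}\int_S|T_R(x,y)|^2dy
\le2+\frac2{V_R}\int_S|T_R(x,y)-D_R(x,y)|^2dy.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:one}}

\noindent\textbf{Subsets.} Assume that $S$ is bounded and that
$|S\cap U|=0$. After removing a null set, $S$ is disjoint from $U$. Let
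$J$ be a cube containing all the sets $S-t$, $|t|\le1$. We apply lemma
\ref{lem:escape} with $X=Y=S$ and
\[
F_R(x,y)=V_R^{-1}|T_R(x,y)|^2\,\one_J(y).
\]
The upper Riesz bound of $\{g_\la\}$ gives
$\int_S|T_R(x,y)|^2dx\le\#\La_R/A$ for every $y$. So condition (a) holds
with $f=C\one_J$. Condition (b) follows from lemma \ref{lem:kernel} and
the concentration of the Fej\'er kernel.

On the other hand, $T_R(x,\cdot)$ is a combination of elements of
$E(\La)$, which is a Riesz basis on $S-t$ as well as on $S$. Hence for
all $|t|\le1$,
\[
\int_{S-t}F_R(x,y)\,dy\ge\frac A{BV_R}\int_S|T_R(x,y)|^2dy.
\]
By lemma \ref{lem:kernel}, the integral of the right-hand side over
$x\in S$ tends to $A|S|/B>0$. This contradicts lemma \ref{lem:escape}.

\medskip
\noindent\textbf{Supersets.} Let $Y=\Omega\setminus S$, and assume that
$|Y|>0$ and $|Y\cap U|=0$. After adding a null set to $S$, the set $Y$
is disjoint from $U$. Fix a compact set $X\subset Y$ of positive measure
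and a cube $J\supset X+B(0,1)$. Let $\psi$ be a smooth function
supported in $B(0,1)$ with $\|\psi\|_2=1$, and put
$k_R(y)=R^{d/2}\psi(Ry)$. For $x\in X$ define
\[
G_x=\sum_{\la\in\La}\widehat{k_R}(\la)\,\overline{e_\la(x)}\,g_\la,\qquad
h_x=k_R(\cdot-x)-G_x,\qquad F_R(x,y)=|h_x(y)|^2.
\]
The function $G_x$ vanishes outside $S$, and its inner products with
$E(\La)$ are those of $k_R(\cdot-x)$. Thus
\begin{equation}\label{eq:annihilate}
\int h_x\overline{e_\la}=0\qquad\forall\la\in\La.
\end{equation}
Also, $h_x$ vanishes outside $S\cup J$, and for large $R$ it vanishes
outside $\Omega$.

Let us check the conditions of lemma \ref{lem:escape}. On $Y$ we have
$h_x=k_R(\cdot-x)$, which gives (b). The decay of $\widehat\psi$ gives
\[
|\widehat{k_R}|^2\le C\sum_{j\ge0}2^{-j}\,V_{2^jR}^{-1}\,\one_{W_{2^jR}}.
\]
As $\La$ is separated and $X$ is bounded, it follows that
\[
\int_X|G_x(y)|^2dx\le C\sum_{\la\in\La}|\widehat{k_R}(\la)|^2|g_\la(y)|^2
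\le C\sum_{j\ge0}2^{-j}\gamma_{2^jR}(y).
\]
Moreover $\int_X|k_R(y-x)|^2dx\le\one_J(y)$. By lemma \ref{lem:kernel},
condition (a) holds with $f=C\one_{S\cup J}$.

Now fix $t$ and write $h_x=h'+h''$, where $h'$ is the restriction of
$h_x$ to $S-t$. By \eqref{eq:frame} for $S-t$, by \eqref{eq:annihilate},
and by the upper inequality in \eqref{eq:frame} for $S$ and for $J$,
\[
A\|h'\|^2\le\sum|\langle h',e_\la\rangle|^2
=\sum|\langle h'',e_\la\rangle|^2\le C\|h''\|^2.
\]
So $\|h''\|^2\ge c\|h_x\|^2$, with $c$ independent of $x$, $t$ and $R$.
Let $\Omega(t_0)$ be the set of $y\in\Omega$ with
$\dist(y,\R^d\setminus\Omega)\le t_0$. If $|t|\le t_0$, every point of
$\Omega$ outside $S-t$ lies in $Y-t$ or in $\Omega(t_0)$. Therefore, for
large $R$,
\[
c\int_Y|k_R(y-x)|^2dy\le c\|h_x\|^2
\le\inf_{|t|\le t_0}\int_{Y-t}F_R(x,y)\,dy+\int_{\Omega(t_0)}F_R(x,y)\,dy.
\]
Integrate over $x\in X$ and let $R\to\infty$. Since $X\subset Y$, the
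left-hand side tends to $c|X|$. By lemma \ref{lem:escape} and condition
(a) we get $c|X|\le\int_{\Omega(t_0)}f$. But $\Omega$ is open, so the
last integral tends to zero with $t_0$. This contradiction completes the
proof.\qed

\begin{remark}
The constant $K(\eps)$ of Theorem \ref{thm:two} must tend to infinity
as $\eps\to0$. Indeed, a set $\La\subset\Z^d$ gives a Riesz basis on
$S\subset[0,1]^d$ with lower bound $A$ exactly when the orthogonal
projections of $L^2([0,1]^d)$ onto $L^2(S)$ and onto the span of
$E(\La)$ are at distance at most $\sqrt{1-A}$, see
\cite[\S2.1]{CZ26}. This condition survives strong limits. So a bounded
$K(\eps)$ would give a Riesz basis on every $S$.
\end{remark}

\section{Compact sets}\label{sec:compact}

\subsection{Auxiliary results}

We use three known theorems on finite systems of vectors.

\begin{itemize}
\item[i.] \cite[Lemma 3]{NOU16} If an $N\times n$ matrix has orthonormal
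columns and rows of equal norm, then some set of its rows forms a matrix
whose squared singular values lie between $cn/N$ and $Cn/N$.
\item[ii.] \cite{BSS12} Let $v_i\in\CC^n$ satisfy $\sum v_iv_i^*=T>0$,
and let $0<\eta\le1$. There are weights $s_i\ge0$, at most
$\lceil(1+\eta)n\rceil$ of them non-zero, with
$c\eta^2T\le\sum s_iv_iv_i^*\le4T$. (See \cite[Theorem 2.1]{BV24} for
the complex case.)
\item[iii.] \cite{BT87} If a matrix has $m$ columns of norm one and has
norm at most $\beta$, then some $cm/\beta^2$ or more of its columns form
a matrix which is bounded below by $c$.
\end{itemize}

We also use standard facts on Gaussian concentration and on random
matrices, see \cite{V18}. For $z\in\CC$ let $\pi(z)$ be the point of the
closed unit disk nearest to $z$, and let $\varphi(z)=\pi(z)-z$. The
function $\varphi$ is odd and $1$-Lipschitz, and vanishes on the disk.
Both functions are applied to matrices entry by entry.

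\begin{claim}\label{cl:gauss}
Let $Z$ be an $m\times k$ matrix with orthonormal columns, and let $H$
be an $l\times m$ matrix with $\|H\|\le1$. Let $G$ be a $k\times L$
matrix of independent standard complex Gaussians, and let $0<\theta<1$.
Then with probability at least $0.99$,
\[
\|H\varphi(\theta ZG)\|\le C\theta(\theta\sqrt L+\sqrt l).
\]
\end{claim}

\begin{proof}
Fix a unit vector $x\in\CC^l$ and put $b=H^*x$. For a column $g$ of $G$
the variable $b^*\varphi(\theta Zg)$ has mean zero. Each $(Zg)_i$ has
variance at most one, so the Gaussian Poincar\'e inequality and
Chebyshev's inequality give
\[
\EE|b^*\varphi(\theta Zg)|^2
\le C\theta^2\sum_i|b_i|^2\,\mathbb P\big(\theta|(Zg)_i|\ge1\big)\le C\theta^4.
\]
Hence $\|x^*H\varphi(\theta ZG)\|$ has mean at most $C\theta^2\sqrt L$.
It is a $\theta$-Lipschitz function of $G$ in the Hilbert--Schmidt norm.
Apply Gaussian concentration and a union bound over a $\frac12$-net of
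at most $5^{2l}$ vectors $x$.
\end{proof}

Call a matrix \emph{unimodular} if all its entries have absolute value
one.

\begin{lemma}\label{lem:complete}
For every $C_0\ge1$ there are constants $\eta_0,c,C>0$ with the
following property. Let $1/n\le\eta\le\eta_0$, and let $F$ be a
unimodular $m\times n$ matrix with $m\le(1+C_0\eta)n$ and
\[
C_0^{-1}\eta^3n\le F^*F\le C_0n.
\]
By repeating some rows of $F$ and then adding columns, one can obtain a
square unimodular matrix of order at most $(1+C\eta)n$ whose squared
singular values lie in $[c\eta^5n,Cn]$.
\end{lemma}

In the proof the constants may depend on $C_0$, which will be absolute
in our application.

\begin{proof}
Let $k=m-n$; we may assume that $k\ge1$. We first complete $F$ with
entries of absolute value at most one, and then make them unimodular.

\medskip
\noindent\textbf{Reserved rows.} By (iii) there is a set $R$ of at least
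$cn$ rows of $F$ such that $\|F^*y\|\ge c\sqrt n\|y\|$ for all $y$
supported on $R$. Let $\Pi$ be the orthogonal projection onto
$\ker F^*$, a space of dimension $k$. For $y\in\ker F^*$ we have
$F^*(y\one_R)=-F^*(y\one_{R^c})$, so $\|y\|\le C\|y\one_{R^c}\|$. Let
the columns of the $m\times k$ matrix $Z$ be an orthonormal basis of
$\{y\one_{R^c}:y\in\ker F^*\}$. The rows of $Z$ in $R$ vanish. If $w$
vanishes on $R$ then
$\langle w,y\one_{R^c}\rangle=\langle\Pi w,y\rangle$ for these $y$, and
therefore
\begin{equation}\label{eq:Z}
\|Z^*w\|\le C\|\Pi w\|.
\end{equation}

\medskip
\noindent\textbf{Bounded entries.} Let $\theta$ be a small absolute
constant, to be fixed shortly, and let
$L=\lceil\max(k/\theta^2,\eta n)\rceil$. Let $\mathcal F$ be the unitary
Fourier matrix of order $L$, let $G$ be a $k\times L$ Gaussian matrix as
above, and put
\[
W_1=\pi(\theta ZG),\qquad W_2=\pi(\theta\mathcal FG^*).
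\]
Write $Z^*W_1=\theta G+E_1$ and $W_2=\theta\mathcal FG^*+E_2$. Apply
claim \ref{cl:gauss} with $H=Z^*$, then with $H=I_m$, and then to the
Gaussian matrix $G\mathcal F^*$ with $Z=H=I_k$. We find a value of $G$
for which
\[
\|E_1\|,\|E_2\|\le C\theta^2\sqrt L,\qquad\|W_1\|\le C(\sqrt L+\sqrt m),
\]
and for which the singular values of $G$ lie in
$[\frac12\sqrt L,2\sqrt L]$. Consider the equations
\begin{equation}\label{eq:reduced}
Ff+W_1u=b_1,\qquad\theta\sqrt L\,\mathcal Fu-W_2v=b_2,
\end{equation}
where $f\in\CC^n$, $u\in\CC^L$ and $v\in\CC^k$. The second equation
gives $u=G^*v/\sqrt L+u'$ with
$\|u'\|\le\|b_2\|/(\theta\sqrt L)+C\theta\|v\|$. Hence
\[
\|Z^*W_1u\|=\Big\|\frac{\theta GG^*v}{\sqrt L}+\theta Gu'+E_1u\Big\|
\ge\theta\sqrt L\Big(\frac14-C\theta\Big)\|v\|-C\|b_2\|,
\]
where $C$ is absolute. Fix $\theta$ so that $C\theta\le\frac18$, and
note that now $\eta n\le L\le C\eta n$. The vector $W_1u$ vanishes on
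$R$, and $\Pi W_1u=\Pi b_1$. So by \eqref{eq:Z} the left-hand side above
is at most $C\|b_1\|$. It follows that
$\|u\|+\|v\|\le C\|(b_1,b_2)\|/\sqrt L$. The first equation then gives
$\|Ff\|\le C\eta^{-1/2}\|(b_1,b_2)\|$, and we conclude that
\begin{equation}\label{eq:solve}
\|(f,u,v)\|\le C\eta^{-2}n^{-1/2}\|(b_1,b_2)\|.
\end{equation}

\medskip
\noindent\textbf{Unimodular entries.} Put $p=L+k$, $A_1=(W_1,0)$ and
$A_2=(\theta\sqrt L\mathcal F,-W_2)$. These matrices have $p$ columns,
entries in the unit disk, and norm at most $C\sqrt n$. If $\eta_0$ is
small then $R$ contains disjoint sets $R_2$ and $R_3$ of sizes $L$ and
$p$. The rows of $A_1$ in $R$ vanish.

For every $a$ in the unit disk there is a number $z$, with $|z|\le1$,
such that $|a\pm z|=1$. So we can choose matrices $N_1,N_2$ for which
$A_i\pm N_i$ are unimodular. On the rows $R_3$ take $N_1$ to be
$\Phi$, the unimodular Fourier matrix of order $p$. The signs of all
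other entries are at our disposal. Choosing them at random we may ensure
that $\|N_i\|\le C\sqrt n$. Our matrix is
\[
M=\begin{pmatrix}
F&A_1+N_1&A_1-N_1\\
F_{R_2}&A_2+N_2&A_2-N_2\\
F_{R_3}&-\Phi&\Phi
\end{pmatrix},
\]
where a subscript indicates a set of rows. It is unimodular, it is
square of order $m+L+p=n+2p\le(1+C\eta)n$, and $\|M\|\le C\sqrt n$.

Let $M(f,x_+,x_-)=y=(y_1,y_2,y_3)$, and put $s=x_++x_-$ and
$z=x_+-x_-$. Then $(y_1)_{R_3}-y_3=2\Phi z$, so
$\|z\|\le\|y\|/\sqrt p$. Further,
\[
Ff+A_1s=y_1-N_1z,\qquad A_2s=y_2-(y_1)_{R_2}+\big((N_1)_{R_2}-N_2\big)z.
\]
These are the equations \eqref{eq:reduced} for $s=(u,v)$, and their
right-hand sides have norm at most $C\eta^{-1/2}\|y\|$. By
\eqref{eq:solve}, $\|(f,x_+,x_-)\|\le C\eta^{-5/2}n^{-1/2}\|y\|$, as
needed.
\end{proof}

\subsection{Proof of Theorem \ref{thm:compact}}

Let $\eta$ be a small absolute multiple of $\eps$. Cover $S$ by
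$n\ge1/\eta$ cubes $h(q+[0,1]^d)$, $q\in Q\subset\Z^d$, with
$nh^d\le(1+\eta)|S|$. This is possible for small $h$ because $S$ is
compact.

Take $N$ so large that $Q$ embeds in $(\Z/N\Z)^d$, and apply (i) to the
corresponding columns of the Fourier matrix of this group. We get
points $a_i\in\R^d$ such that the vectors
$v_i=(e(-\langle a_i,q\rangle))_{q\in Q}$ satisfy
$cn\le\sum v_iv_i^*\le Cn$. Let $s_i$ be the weights from (ii). Taking
traces shows that $\sum s_i\le Cn$. Let $F$ be the matrix which contains
the row $v_i^*$ exactly $\lceil\eta s_i\rceil$ times. It has at most
$(1+C\eta)n$ rows. Since
$\eta s_i\le\lceil\eta s_i\rceil\le\eta s_i+1$, we have
$c\eta^3n\le F^*F\le Cn$.

Lemma \ref{lem:complete} gives a square unimodular matrix $M$, of order
$n'\le(1+C\eta)n$, with squared singular values in $[c\eta^5n,Cn]$. Its
first $n$ columns have the form $(e(\langle a_i,q\rangle))_{i\le n'}$,
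$q\in Q$, where the $a_i$ now need not be distinct. Move the $a_i$
slightly, so that their first coordinates and the number $1$ become
linearly independent over the rationals. By Kronecker's theorem, each of
the other columns can be approximated as closely as we like by
$(e(\langle a_i,q\rangle))_{i\le n'}$, with infinitely many choices of
$q\in\Z\times\{0\}^{d-1}$. So there is a set $Q'\supset Q$ of $n'$
points for which the squared singular values of
$(e(\langle a_i,q\rangle))_{i\le n',\,q\in Q'}$ lie in $[c\eta^5n,Cn]$.

Put $S'=h(Q'+[0,1]^d)$. Then $S'\supset S$ and
$|S'|=n'h^d\le(1+\eps)|S|$. By lemma \ref{lem:matrix} and a dilation,
$S'$ has a Riesz basis with bounds $c\eta^5nh^d$ and $Cnh^d$.\qed

\section{Proof of lemma \ref{lem:U}}\label{sec:U}

We take $U$ to be a random union of tiny cubes. The measure $\nu$ will
be split into a heavy part, which is translated into $U$, and a light
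part, which hardly notices this constraint. To separate the two we use a
rapidly decreasing sequence of thresholds, as is usual in regularity
arguments.

\medskip
\noindent\textbf{Construction.} Choose $0<\delta<1$ with
$2\delta\,(4(2n^2+5)/n)^d<\eps$, and put $\kappa=n^d(2n+1)^d$. Let
$\alpha_0=1$. Given $\alpha_i$, let $k_i=\lfloor1/\alpha_i\rfloor+1$ and
choose $0<\alpha_{i+1}<\alpha_i$ so that
\begin{equation}\label{eq:alpha}
\kappa\,\delta^{-2k_i}\,3^dk_i^2\,\alpha_{i+1}\le\frac1{2n^2}.
\end{equation}
Put $k=2k_n$, and choose $\tau>0$ so that
\begin{equation}\label{eq:tau}
3\kappa\,\delta^{-k}\tau\le\frac1{2n^2}.
\end{equation}

For an integer $M$ let $I_0=\{0,\dotsc,M-1\}^d$. Let $Z$ contain each
integer point of $[-(n^2+2)M,(n^2+2)M]^d$ independently, with
probability $\delta$. We claim that if $M$ is large then, with positive
probability, $\#Z\le2\delta((2n^2+5)M)^d$ and
\begin{equation}\label{eq:pseudo}
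\big|\#\{u\in I:u+H\subset Z\}-\delta^{\#H}\#I\big|\le\tau M^d
\end{equation}
for every box $I\subset I_0$ and every set $H$ of at most $k$ integer
points of $[-(n^2+1)M,(n^2+1)M]^d$. Indeed, the first condition holds
with probability at least $\frac12$. The count in \eqref{eq:pseudo} has
mean $\delta^{\#H}\#I$. It depends on at most $kM^d$ independent
variables, each of which can change it by at most $k$. By the bounded
differences inequality, \eqref{eq:pseudo} fails with probability at most
$2\exp(-2\tau^2M^d/k^3)$. The number of pairs $(I,H)$ is polynomial in
$M$, and the claim follows.

Fix such $M$ and $Z$, and put
\[
\rho=\frac1{nM},\qquad U=\bigcup_{z\in Z}\rho\big(z+(-1,3)^d\big).
\]
Then $|U|<\eps$ by the choice of $\delta$.

\medskip
\noindent\textbf{The heavy part.} Let $Y$, $\nu$ and $x$ be as in the
lemma. We may assume that $\nu$ is a probability measure. Consider the
cubes $C_a=\rho(a+[0,1)^d)$, $a\in\Z^d$. For some $0\le i<n$, the cubes
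with $\alpha_{i+1}\le\nu(C_a)<\alpha_i$ have total mass at most $1/n$.
Fix this $i$. Let $H$ consist of all $a$ with $\nu(C_a)\ge\alpha_i$,
together with the index of the cube containing $x$. Then
$H\subset[-n^2M,n^2M]^d$ and $j=\#H\le k_i$. Let $\nu'$ be the
restriction of $\nu$ to the cubes of mass less than $\alpha_{i+1}$.

Define a weight on $[0,1/n)^d$ by
\[
w(t)=\delta^{-j}\,\one_{\{u+H\subset Z\}}\qquad(t\in C_u,\ u\in I_0).
\]
By \eqref{eq:pseudo} and \eqref{eq:tau}, the average of $w$ is at least
$\frac12$. If $w(t)>0$ then $U$ contains $B(x,\rho)+t$, and also $C_a+t$
for every $a\in H$. These cubes $C_a$ are then disjoint from $Y-t$, so
\begin{equation}\label{eq:heavy}
\nu(Y-t)\le\nu'(Y-t)+\frac1n\qquad\text{whenever }w(t)>0.
\end{equation}

\medskip
\noindent\textbf{The light part.} Let $W=w-1$ on $[0,1/n)^d$ and $W=0$
elsewhere, and let $r(b)=\int W(t)W(t+b)\,dt$. Since
$|W|\le\delta^{-j}$, we always have $|r(b)|\le\delta^{-2j}n^{-d}$.

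Suppose that $\beta\in\Z^d$ and $\beta\notin H-H$. If
$\|\beta\|_\infty\ge M$ then $r(\rho\beta)=0$. Otherwise expand the
product in the definition of $r(\rho\beta)$. Apply \eqref{eq:pseudo} on
the box $I_0\cap(I_0-\beta)$ to the sets $H$ and $H+\beta$ and to their
union, which has $2j\le k$ points. The main terms cancel, and we get
\begin{equation}\label{eq:corr}
|r(\rho\beta)|\le3\tau\delta^{-2j}n^{-d}.
\end{equation}
If $y\in C_a$ and $y'\in C_{a'}$, then $r(y-y')$ is a convex combination
of the numbers $r(\rho\beta)$ with $\beta\in a-a'+\{-1,0,1\}^d$. So
$r(y-y')$ also satisfies the bound \eqref{eq:corr}, unless
$a-a'\in H-H+\{-1,0,1\}^d$. For each $y'$ this exception involves at
most $3^dj^2$ cubes $C_a$, each of $\nu'$-mass less than
$\alpha_{i+1}$. Therefore
\[
\|W*\nu'\|_2^2=\iint r(y-y')\,d\nu'(y)\,d\nu'(y')
\le\delta^{-2j}n^{-d}\big(3\tau+3^dj^2\alpha_{i+1}\big).
\]
The function $W*\nu'$ is supported in a cube of volume at most
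$(2n+1)^d$. By the Cauchy--Schwarz inequality, \eqref{eq:alpha} and
\eqref{eq:tau},
\[
\Big|n^d\int W(t)\,\nu'(Y-t)\,dt\Big|^2=\Big|n^d\int_YW*\nu'\Big|^2
\le\kappa\,\delta^{-2j}\big(3\tau+3^dj^2\alpha_{i+1}\big)\le\frac1{n^2}.
\]
In other words, the averages of $w(t)\nu'(Y-t)$ and of $\nu'(Y-t)$ over
$[0,1/n)^d$ differ by at most $1/n$. As the average of $w$ is at least
$\frac12$, there is a $t$ with $w(t)>0$ and
\[
\nu'(Y-t)\le2n^d\int_{[0,1/n]^d}\nu(Y-s)\,ds+\frac2n.
\]
Together with \eqref{eq:heavy}, this proves the lemma.\qed

\begin{thebibliography}{NOU16}

\bibitem[AN25]{AN25} Thibaud Alemany and Shahaf Nitzan, \emph{On the
lower Riesz basis bound of exponential systems over an interval}.
arXiv:2501.11598.

\bibitem[A79]{A79} Sergei A. Avdonin, \emph{On the question of Riesz
bases of exponential functions in $L^2$}. Vestnik Leningrad Univ. Math.
7 (1979), 203--211.

\bibitem[BSS12]{BSS12} Joshua Batson, Daniel A. Spielman and Nikhil
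Srivastava, \emph{Twice-Ramanujan sparsifiers}. SIAM J. Comput. 41
(2012), 1704--1721.

\bibitem[BT87]{BT87} Jean Bourgain and Lior Tzafriri, \emph{Invertibility
of ``large'' submatrices with applications to the geometry of Banach
spaces and harmonic analysis}. Israel J. Math. 57 (1987), 137--224.

\bibitem[BV24]{BV24} Marcin Bownik and Jordy Timo van Velthoven,
\emph{On exponential frames near the critical density}.
arXiv:2411.19562.

\bibitem[CZ26]{CZ26} Ming-Liang Chen and Jia Zheng, \emph{Exponential
Riesz bases on convex bodies and cylinders}. arXiv:2612.33279.

\bibitem[DL22]{DL22} Alberto Debernardi and Nir Lev, \emph{Riesz bases
of exponentials for convex polytopes with symmetric faces}. J. Eur.
Math. Soc. 24 (2022), 3017--3029.

\bibitem[GL14]{GL14} Sigrid Grepstad and Nir Lev, \emph{Multi-tiling and
Riesz bases}. Adv. Math. 252 (2014), 1--6.

\bibitem[GL18]{GL18} \bysame, \emph{Riesz bases, Meyer's quasicrystals,
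and bounded remainder sets}. Trans. Amer. Math. Soc. 370 (2018),
4273--4298.

\bibitem[K15]{K15} Mihail N. Kolountzakis, \emph{Multiple lattice tiles
and Riesz bases of exponentials}. Proc. Amer. Math. Soc. 143 (2015),
741--747.

\bibitem[KL11]{KL11} Gady Kozma and Nir Lev, \emph{Exponential Riesz
bases, discrepancy of irrational rotations and BMO}. J. Fourier Anal.
Appl. 17 (2011), 879--898.

\bibitem[KN15]{KN15} Gady Kozma and Shahaf Nitzan, \emph{Combining Riesz
bases}. Invent. Math. 199 (2015), 267--285.

\bibitem[KN16]{KN16} \bysame, \emph{Combining Riesz bases in $\R^d$}.
Rev. Mat. Iberoam. 32 (2016), 1393--1406.

\bibitem[KNO23]{KNO23} Gady Kozma, Shahaf Nitzan and Alexander Olevskii,
\emph{A set with no Riesz basis of exponentials}. Rev. Mat. Iberoam. 39
(2023), 2007--2016.

\bibitem[L21]{L21} Dae Gwan Lee, \emph{On construction of bounded sets
not admitting a general type of Riesz spectrum}. arXiv:2108.07760.

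\bibitem[L26]{L26} \bysame, \emph{Countable unions of intervals without
Riesz spectra}. arXiv:2610.40400.

\bibitem[MSS15]{MSS15} Adam W. Marcus, Daniel A. Spielman and Nikhil
Srivastava, \emph{Interlacing families II: Mixed characteristic
polynomials and the Kadison--Singer problem}. Ann. of Math. 182 (2015),
327--350.

\bibitem[MM10]{MM10} Basarab Matei and Yves Meyer, \emph{Simple
quasicrystals are sets of stable sampling}. Complex Var. Elliptic Equ.
55 (2010), 947--964.

\bibitem[NO12]{NO12} Shahaf Nitzan and Alexander Olevskii,
\emph{Revisiting Landau's density theorems for Paley--Wiener spaces}.
C. R. Acad. Sci. Paris 350 (2012), 509--512.

\bibitem[NOU16]{NOU16} Shahaf Nitzan, Alexander Olevskii and Alexander
Ulanovskii, \emph{Exponential frames on unbounded sets}. Proc. Amer.
Math. Soc. 144 (2016), 109--118.

\bibitem[OC26]{OC26} Joaquim Ortega-Cerd\`a, \emph{There are no Riesz
bases of exponentials in balls and triangles}. arXiv:2609.18426.

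\bibitem[V18]{V18} Roman Vershynin, \emph{High-dimensional probability}.
Cambridge University Press, 2018.

\bibitem[W26]{W26} Zhiqiang Wan, \emph{Sets with no Riesz bases of
exponentials}. arXiv:2609.16674.

\bibitem[Y01]{Y01} Robert M. Young, \emph{An introduction to nonharmonic
Fourier series}. Revised first edition, Academic Press, 2001.

\end{thebibliography}
\end{document}
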